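\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\P{{\mathcal P}}
\def\G{{\mathcal G}}
\def\UU{{\mathfrak U}}
\def\Tr{\operatorname{Tr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\vir{{{\rm Vir}_c}}
\def\diff{{{\rm Diff}^+(S^1)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{{\huge{\bf Classification of Conformal Nets Just Above Central Charge One}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conformal nets on the circle have been classified for central charge $c<1$ and, under additional hypotheses, for $c=1$. Here we obtain a classification on an interval beyond $1$: every conformal net with $1<c\le 1.01$ is the Virasoro net. No rationality or finiteness condition is assumed. In particular, the central charges of unitary rational chiral theories, which accumulate at $1$ from below, do not accumulate at $1$ from above.

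The main tool is a form of positivity of the energy which holds on the torus after space and time have been interchanged. We combine it with the integrality of the number of primary fields, and with the absence of null vectors in charged Virasoro sectors when $c>1$.
\end{abstract}

\section{Introduction}

Every chiral conformal field theory contains the theory generated by its stress-energy tensor. In the algebraic framework this means that a conformal net $\A$ contains a Virasoro net $\vir$, and that its vacuum Hilbert space is a sum of charged sectors of $\vir$. The possible summands are known. Weiner \cite{Weiner06} proved that the energy is positive in every representation of a conformal net. Together with \cite{Carpi,Weiner17}, this identifies the sectors of $\vir$ with the irreducible unitary lowest weight modules of the Virasoro algebra. One of the main reasons for wanting this list is the question that comes after it: which sums of these sectors are the vacuum space of a net?

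For $c<1$ the question was answered by Kawahigashi and Longo \cite{KL}. For $c=1$ it was answered, under a condition on the spectrum, by Carpi \cite{Carpi} and Xu \cite{Xu}; for vertex operator algebras with $c=1$ see the early argument of Kiritsis \cite{Kiritsis} and the recent works \cite{GR,CGG}. All this rests on the degenerate Virasoro modules that exist for $c\le1$. For $c>1$ there are none apart from the vacuum module, and as far as we know the conformal nets have not been classified for any such value of $c$. The closest result is again due to Carpi \cite{Carpi}, who excluded local extensions of compact type for $c\ge25$.

The examples do suggest that something happens just above $1$. The central charges produced there by cosets were studied by Bowcock and Goddard \cite{BG}. The smallest value $c>1$ at which we know a net other than $\vir$ is $8/7$, that of the $\ZZ_5$ parafermions. For two-dimensional theories the apparently empty region near $c=1$ has been explored with the numerical bootstrap \cite{KPV}. But we know of no earlier argument that prevents the central charges of unitary rational theories from converging to $1$ from above, as those of the minimal models do from below.

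We shall prove that the gap exists (Theorem \ref{main}):
\begin{quote}
{\it Every conformal net with central charge $1<c\le1.01$ is isomorphic to $\vir$.}
\end{quote}
Thus in this interval there is no completely rational net, and no unitary strongly rational vertex operator algebra. One may compare this with Haagerup's work \cite{Haagerup} on subfactors of index slightly larger than $4$, where only the Temperley--Lieb standard invariant survives. We do not determine the true length of the gap: its right endpoint lies between $1.01$ and $8/7$.

The idea is best seen by pretending that $c$ is infinitesimally larger than $1$. Let $n_h$ be the number of primary fields of weight $h\ge1$; it is easy to see that $n_1=n_2=0$. Define an even function $f$ on the line by
$$f(0)=2,\qquad f(1)=-1,\qquad f(\sqrt h)=n_h\quad(h\ge3),$$
and $f=0$ elsewhere. It records the coefficients of the vacuum character multiplied by the Dedekind function. The only negative value comes from the null vector $L_{-1}\Omega$, and this is where $c>1$ differs from $c=1$. The modular transformation $\tau\mapsto-1/\tau$ acts on $f$ as the Fourier transform. If the transformed character counts states with positive weights, then $f$ is positive definite, so $f(x-y)=\langle e_x,e_y\rangle$ for some vectors $e_x$. Suppose that $n_4=0$ and $n_N\ge1$. Then $2e_0+3e_1+2e_2$ has squared norm $10$, while its inner product with its translate by $\sqrt N$ is at least $13$. This is impossible.

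Three difficulties have to be overcome. First, the character of a general net is not a modular function, so the positivity just used needs a proof. We derive it in Section \ref{sec:pos} from the modular theory of the local algebras (Theorem \ref{crossed}). Second, the argument breaks down if $n_4>0$, as it must, since many nets with $c=1$ have a primary field of weight $4$. We use the four-point function to show that for $c>1$ such a field forces another one, of weight $6$ or $8$. Third, when $c-1$ is not infinitesimal the transformed character may contain weights below $(c-1)/24$. These correspond to imaginary frequencies, whose effect grows exponentially with $\sqrt N$, and they must be controlled uniformly in $N$.

Extracting information from the transformed character goes back to Cardy \cite{Cardy}. The use of test functions with sign conditions is borrowed from Cohn and Elkies \cite{CE} and Hellerman \cite{Hellerman}, and the strength of integrality in this setting was emphasized by Kaidi and Perlmutter \cite{KP}. We also rely on two recent theorems of Henriques and Tener \cite{HT1,HT2}, which are recalled in the next section.

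\section{Preliminaries}

\subsection{Conformal nets and their modular structure}

A {\bf conformal net} is understood as in \cite{Weiner06}. It assigns to each interval $I\subset S^1$ a von Neumann algebra $\A(I)$ on a Hilbert space $\H$, subject to isotony and locality. It is covariant under a strongly continuous projective unitary representation $U$ of $\diff$ with positive energy, and a diffeomorphism that is trivial on $I$ acts trivially on $\A(I)$. There is a cyclic M\"obius invariant unit vector $\Omega$, unique up to a phase.

The generators $L_n$ of $U$ form a unitary representation of the Virasoro algebra, whose central charge $c$ is called the central charge of $\A$. The smeared stress-energy tensor satisfies linear energy bounds and is affiliated with the local algebras. It generates a subnet, whose restriction to its own vacuum subspace is the Virasoro net $\vir$. If that subspace is all of $\H$, then Haag duality gives $\A=\vir$. For these facts see \cite{BSM,Carpi,CKLW}. Throughout the paper $c>1$.

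We shall use the following results, valid for every conformal net.
\begin{itemize}
\item[(a)] {\it Split property} \cite{MTW}. If $\overline{I_1}\subset I_2$, there is a type I factor between $\A(I_1)$ and $\A(I_2)$.
\item[(b)] {\it Trace class condition} \cite[Theorem B]{HT2}. The operator $e^{-sL_0}$ is of trace class for every $s>0$.
\item[(c)] {\it Fields} \cite[Theorem A]{HT1}. The finite-energy vectors of $\H$ form a unitary vertex operator algebra $V=\bigoplus_{n\ge0} V_n$, with $V_0=\CC\Omega$ and with the $L_n$ as Virasoro operators. (The assumption $\dim V_n<\infty$ made in \cite{HT1} follows from (b).)
\end{itemize}

Let $S^1_+$ be the upper half circle, let $\M=\A(S^1_+)$, and let $\Delta,J$ be the modular operator and conjugation of $(\M,\Omega)$. The conjugation implements the reflection $z\mapsto\bar z$, and $JL_nJ=L_n$, see \cite{BSM,CKLW}. Let $\gamma_s$, $s\ge0$, be the suitably parametrized semigroup of M\"obius transformations which fix $\pm i$ and map $S^1_+$ into itself. Buchholz, D'Antoni and Longo \cite[Sect.~3]{BDL} proved that
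\begin{equation}\label{bdl}
e^{-sL_0}\Delta^{1/4}x\Omega=\Delta^{1/4}\,U(\gamma_s)xU(\gamma_s)^*\,\Omega\qquad(x\in\M).
\end{equation}

For $r\ge1$ let $\P_r\subset\H^{r\times r}$ be the closure of the set of matrices $[\Delta^{1/4}x_{ij}\Omega]$, where $[x_{ij}]$ is a positive element of $M_r(\M)$. This is the natural cone of $M_r(\M)$, see \cite[Chapter IX]{Takesaki}. It is self-dual. For a rectangular matrix $[a_{ik}]$ over $\M$, the map
\begin{equation}\label{conemap}
[\xi_{kl}]\longmapsto\Big[\sum_{k,l}a_{ik}Ja_{jl}J\,\xi_{kl}\Big]
\end{equation}
sends one such cone into another. We call $K\in{\rm B}(\H)$ {\bf completely positive} if, acting entrywise, it preserves every $\P_r$. By (\ref{bdl}), $e^{-sL_0}$ is completely positive.

\subsection{Characters and correlation functions on the torus}

For $h\ge0$ let $L(c,h)$ be the irreducible Virasoro module of lowest weight $h$. It is unitary, and for $h>0$ it is a Verma module \cite{KR}. Put
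$$a=\sqrt{\frac{c-1}{24}},\qquad P_h=\sqrt{h-a^2},$$
so that $P_h$ is imaginary for $h<a^2$, and $P_0=ia$. With $q=e^{2\pi i\tau}$ and $\eta$ the Dedekind function, the characters $\Tr q^{L_0-c/24}$ of these modules are
\begin{equation}\label{chars}
\chi_h(\tau)=\frac{q^{P_h^2}}{\eta(\tau)}\quad(h>0),\qquad
\chi_0(\tau)=\frac{q^{P_0^2}-q^{P_1^2}}{\eta(\tau)}.
\end{equation}
Let $n_h$ be the dimension of the space of primary vectors in $V_h$. Then $V=L(c,0)\oplus\bigoplus_{h\ge1}n_hL(c,h)$, and the {\bf vacuum character} of $\A$ is $\chi_\A=\chi_0+\sum_{h\ge1}n_h\chi_h$.

In the coordinate $z\in\CC/\ZZ$ the stress-energy tensor is
$$T(z)=-4\pi^2\sum_{n\in\ZZ}\Big(L_n-\frac c{24}\delta_{n,0}\Big)e^{-2\pi inz}.$$
Let $\zeta(z)=\partial_z\log\vartheta_1(z;\tau)$, where $\vartheta_1$ is the odd theta function of the lattice $\ZZ+\tau\ZZ$. For a holomorphic function $f$ on the upper half-plane define $D_0f=f$ and
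\begin{align}
D_{n+1}f(z,z_1,\dots,z_n)={}&\Big[2\pi i\,\partial_\tau+\sum_j\big(\zeta(z-z_j)\partial_{z_j}-2\zeta'(z-z_j)\big)\Big]D_nf\nonumber\\
&-\frac c{12}\sum_j\zeta'''(z-z_j)\,D_{n-1}f(z_1,\dots,\widehat{z_j},\dots,z_n).\label{ward}
\end{align}
The Ward identities on the torus \cite{EO,Zhu} say that on $\H$, and on each $L(c,h)$,
\begin{equation}\label{trace}
\Tr\,T(z_1)\cdots T(z_n)\,q^{L_0-c/24}=D_n\chi(z_1,\dots,z_n;\tau)
\end{equation}
when $\im z_1<\dots<\im z_n<\im z_1+\im\tau$. Here $\chi$ is the corresponding character.

Each $D_n$ is a differential operator in $\tau$. A differential operator is determined by its values on the functions $\chi_h$, $h>0$. Hence for every $f$ the function $D_nf$ is symmetric, translation invariant and elliptic in the $z_j$, with poles only at coinciding points. Moreover, if $\tilde f(\tau)=f(-1/\tau)$, then
\begin{equation}\label{covariance}
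D_n\tilde f(z_1,\dots,z_n;\tau)=\tau^{-2n}D_nf(z_1/\tau,\dots,z_n/\tau;-1/\tau).
\end{equation}
Indeed, by $\zeta(z/\tau;-1/\tau)=\tau\zeta(z;\tau)+2\pi iz$ and translation invariance, the right-hand side satisfies the recursion (\ref{ward}). We omit the index $n$ when it is clear from the arguments.

\section{Proof of the Positivity in the Crossed Channel}\label{sec:pos}

In this section $\A$ is any conformal net with $c>1$. We shall show that $\chi_\A(-1/\tau)$ is a positive superposition of the characters $\chi_h(\tau)$. The local algebras enter only through the first two lemmas.

\begin{lemma}\label{cptrace}
If $K$ is completely positive and of trace class, then $\Tr K\ge0$.
\end{lemma}
\begin{proof}
By the split property there are type I factors $\N_1\subset\N_2\subset\cdots$, each containing the algebra of some interval, whose union is weakly dense in $\M$. The vector $\Omega$ is cyclic and separating for $\N_n$; let $\Delta_n$ be the modular operator.

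The closed forms of $\Delta_n$ and $\Delta$ are all given by $x\Omega\mapsto\|x^*\Omega\|^2$. Their domains increase, and by Kaplansky's theorem $\bigcup_n\N_n\Omega$ is a core for $\Delta^{1/2}$. Therefore $\Delta_n\ge\Delta$, and $\Delta_n\to\Delta$ in the strong resolvent sense by monotone convergence of forms \cite[Sect.~VIII.3]{Kato}. Since the square root is operator monotone,
$$R_n\,\Delta_n^{1/4}x\Omega=\Delta^{1/4}x\Omega\qquad(x\in\N_n)$$
defines a contraction $R_n$ on $\H$. It maps the natural cone of $M_r(\N_n)$ into $\P_r$.

For $x\in\N_m$ and $n\ge m$ the norm $\|\Delta_n^{1/2}x\Omega\|$ does not depend on $n$. Cutting off the large spectral values, we conclude that $\Delta_n^{1/4}x\Omega\to\Delta^{1/4}x\Omega$. Thus the contractions $R_n$, and with them $R_n^*$, converge strongly to $1$. It follows that $\Tr R_n^*KR_n\to\Tr K$.

Now identify $\H$, as the standard form of $\N_n$, with a space of Hilbert--Schmidt operators. The matrix units $e_{ij}$ are an orthonormal basis, and $[e_{ij}]_{i,j\le r}$ lies in the natural cone of $M_r(\N_n)$. So both $[R_ne_{ij}]$ and $[KR_ne_{ij}]$ lie in $\P_r$, and self-duality gives
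$$\sum_{i,j\le r}\langle R_ne_{ij},KR_ne_{ij}\rangle\ge0 .$$
Let $r\to\infty$ and then $n\to\infty$.
\end{proof}

For a tuple ${\bf z}=(z_1,\dots,z_n)$ write ${\bf z}^\sharp=(-\bar z_1,\dots,-\bar z_n)$. The next lemma is reflection positivity for a reflection of {\it space}.

\begin{lemma}\label{rp}
Let $s>0$. Let ${\bf z}_\alpha$ be finitely many tuples, possibly empty, each consisting of points of the strip $0<\re z<\frac12$ that are distinct modulo $is\ZZ$. Then for all $\lambda_\alpha\in\CC$
$$\sum_{\alpha,\beta}\lambda_\alpha\bar\lambda_\beta\,D\chi_\A({\bf z}_\alpha,{\bf z}_\beta^\sharp;is)\ge0 .$$
\end{lemma}
\begin{proof}
By periodicity and continuity we may assume that the imaginary parts which occur are $0<y_1<\dots<y_r<s$, and that each tuple has at most one point at each height. Put $y_{r+1}=y_1+s$. For $a_l^\alpha\in\M$ consider
$$K=\sum_{\alpha,\beta}\lambda_\alpha\bar\lambda_\beta\prod_{l=1}^r\Big(a_l^\alpha\,Ja_l^\beta J\;e^{-2\pi(y_{l+1}-y_l)L_0}\Big).$$
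This operator is of trace class. It is also completely positive. Indeed, if $[\xi_{ij}]$ lies in one of the cones, so does the matrix whose entry at $((i,\alpha),(j,\beta))$ is $\xi_{ij}$. Apply to it alternately $e^{-2\pi(y_{l+1}-y_l)L_0}$ and the map (\ref{conemap}) for the diagonal matrix with entries $a_l^\alpha$. A last application of (\ref{conemap}), with the scalars $\lambda_\alpha$, produces $[K\xi_{ij}]$. Hence $\Tr K\ge0$.

If ${\bf z}_\alpha$ has no point at height $y_l$, take $a_l^\alpha=1$. If it has the point $x+iy_l$, take $a_l^\alpha=(e^{i\varepsilon T(\varphi)}-1)/i\varepsilon$, where $T(\varphi)=\int\varphi(u)T(u)\,du$ and $\varphi$ is a real test function of integral $1$ supported near $x$. Let $\varepsilon\to0$. By the energy bounds, for $\delta>0$ the operators $a_l^\alpha Ja_l^\beta Je^{-\delta L_0}$ stay bounded and converge strongly, so the traces converge. Since $JT(u)J=T(-u)$, equation (\ref{trace}) shows that the limit is a positive multiple of the sum in the statement, smeared with the functions $\varphi$. Two insertions at the same height have disjoint supports, so (\ref{trace}) applies to them by continuity. Finally let the supports shrink to points.
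\end{proof}

We now interchange the two cycles of the torus. Let $\UU$ be the enveloping algebra of the Virasoro algebra at central charge $c$, with $L_n^*=L_{-n}$. Let $\UU_n$ be the subspace of elements that raise $L_0$ by $n$. Taking Fourier coefficients in (\ref{trace}), we obtain for each $Y\in\UU_0$ a unique differential operator $D_Y$ in $\tau$ such that
$$D_Y\chi_h=\Tr_{L(c,h)}Yq^{L_0-c/24}\qquad(h>0).$$
For $t>0$ define
$$\Lambda_t(Y)=(D_Y\tilde\chi_\A)(it),\qquad\text{where }\tilde\chi_\A(\tau)=\chi_\A(-1/\tau).$$
This is linear in $Y$ and real analytic in $t$, and $\Lambda_t(1)=\chi_\A(i/t)$. By the uniqueness of $D_Y$, the following properties of traces carry over:
\begin{align}
-\tfrac1{2\pi}\,\partial_t\Lambda_t(Y)&=\Lambda_t\big(Y(L_0-\tfrac c{24})\big)&&(Y\in\UU_0),\label{deriv}\\
\Lambda_t(XY)&=e^{-2\pi nt}\Lambda_t(YX)&&(X\in\UU_n,\ Y\in\UU_{-n}).\label{kms}
\end{align}

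\begin{proposition}\label{measures}
There are complex Radon measures $m_Y$ on $\RR$, linear in $Y\in\UU_0$, such that $\Lambda_t(Y)=\int e^{-2\pi t(E-c/24)}dm_Y(E)$ for all $t>0$. They are supported in $[0,\infty)$ and absolutely continuous with respect to $m_1$. Moreover $dm_{YL_0}=E\,dm_Y$, and for $X\in\UU_n$, $Y\in\UU_{-n}$ and bounded Borel sets $B$,
$$m_{X^*X}\ge0,\qquad m_{XY}(B+n)=m_{YX}(B).$$
\end{proposition}
\begin{proof}
The map $z\mapsto z/it$ sends the strip $0<\im z<t/2$ onto the strip of Lemma \ref{rp}, and it turns complex conjugation into $\sharp$. So by (\ref{covariance}) the kernel $D\tilde\chi_\A(\bar{\bf w},{\bf z};it)$ is positive definite on tuples of distinct points of that strip. Write $X\in\UU_n$ as a sum of monomials in the Fourier modes of $T$. Represent each monomial by integrals over horizontal circles of increasing height in the strip. The conjugate integrals over the reflected circles represent $X^*$. Hence $\Lambda_t(X^*X)\ge0$.

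Apply this to $Xp(L_0)$, with $p$ a polynomial, and use (\ref{deriv}). We find that the Hankel matrices $[\phi^{(i+j)}(t)]$ of the real analytic function $\phi(t)=\Lambda_t(X^*X)$ are positive semidefinite. By the theorem of Hamburger and Widder \cite[Chapter VI]{Widder}, such a function is the two-sided Laplace transform of a positive measure. The elements $X^*X$ span $\UU_0$, so all the $m_Y$ exist. The stated identities follow from (\ref{deriv}), (\ref{kms}) and the uniqueness of Laplace transforms. The Cauchy--Schwarz inequality $|m_Y(B)|^2\le m_1(B)\,m_{Y^*Y}(B)$ gives absolute continuity.

It remains to see that the energy is positive. Put $u=m_{L_{-1}L_1}\ge0$. Then
$$u(B+1)=m_{L_1L_{-1}}(B)=u(B)+2\int_BE\,dm_1(E).$$
For bounded $B\subset(-\infty,0)$ this gives $u(B)\ge u(B+1)$, with strict inequality if $m_1(B)>0$. In that case $u(B-j)\ge u(B)>0$ for all $j\ge1$, and the Laplace transform of $u$ would diverge. Hence $m_1$ vanishes on $(-\infty,0)$.
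\end{proof}

\begin{theorem}\label{crossed}
For every conformal net $\A$ with $c>1$ there is a positive measure $\nu_\A$ on $[0,\infty)$ such that
$$\chi_\A(i/t)=\int\chi_h(it)\,d\nu_\A(h)\qquad(t>0).$$
\end{theorem}
\begin{proof}
Choose a $\ZZ$-periodic Radon measure $\tilde m$ with $m_1\ll\tilde m$, and put $\sigma_E(Y)=\frac{dm_Y}{d\tilde m}(E)$. The algebra $\UU$ has countable dimension. So for almost every coset of $\ZZ$, the $\sigma_E$ with $E$ in that coset are linear functionals on $\UU_0$ which vanish for $E<0$ and satisfy
\begin{equation}\label{axioms}
\sigma_E(X^*X)\ge0,\qquad\sigma_{E+n}(XY)=\sigma_E(YX),\qquad\sigma_E(ZL_0)=E\,\sigma_E(Z)
\end{equation}
for $X\in\UU_n$, $Y\in\UU_{-n}$, $Z\in\UU_0$. Fix such a coset, and let $h$ be its least element with $\sigma_h\ne0$.

By (\ref{axioms}), $\sigma_h$ vanishes on $\UU_nL_n$ for $n>0$. By the Poincar\'e--Birkhoff--Witt theorem, $\sigma_h$ is therefore $\nu_h:=\sigma_h(1)\ge0$ times the state of the lowest weight vector $v\in L(c,h)$. Given $n\ge0$, choose $X_i\in\UU_n$ such that the vectors $X_iv$ form an orthonormal basis of level $n$, and put $e=\sum_iX_iX_i^*$. Then $e$ acts as the identity on that level. If $\Tr_n$ denotes the trace over it, then
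$$\sigma_{h+n}(eZ)=\sigma_{h+n}(Ze)=\sum_i\sigma_h(X_i^*ZX_i)=\nu_h\Tr_nZ\qquad(Z\in\UU_0).$$
Consequently
$$\sigma_{h+n}(Z)-\nu_h\Tr_nZ=\sigma_{h+n}\big((1-e)Z(1-e)\big).$$
The right-hand side shows that these differences are again positive. The left-hand side shows that they have the other two properties in (\ref{axioms}), and that they vanish for $n=0$. Repeating the argument, we get
$$\sigma_E(1)=\sum_h\nu_h\dim L(c,h)_E,\qquad\nu_h\ge0,$$
where $h$ runs over the elements of the coset in $[0,E]$. This triangular system determines $\nu_h$ as a measurable function of $h$. Put $d\nu_\A=\nu_h\,d\tilde m(h)$ and integrate against $e^{-2\pi t(E-c/24)}d\tilde m(E)$.
\end{proof}

We shall use the theorem in the form of a summation formula. Let $\hat F(\omega)=\int F(x)e^{i\omega x}dx$. By a {\bf test function} we now mean an even function which is a finite sum of terms $p(x)e^{-\lambda(x-x_0)^2}$, with $p$ a polynomial, $\lambda>0$ and $x_0\in\RR$.

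\begin{corollary}
Put $\nu=\sqrt2\,\nu_\A$. For every test function $F$,
\begin{equation}\label{sum}
F(ia)-F(P_1)+\sum_{h\ge1}n_hF(P_h)=\int\hat F(4\pi P_h)\,d\nu(h)-\nu(\{0\})\,\hat F(4\pi P_1).
\end{equation}
\end{corollary}
\begin{proof}
For $F(x)=e^{-2\pi x^2/t}$ we have $\hat F(4\pi P)=\sqrt{t/2}\,e^{-2\pi tP^2}$. In this case (\ref{sum}) is Theorem \ref{crossed}, by (\ref{chars}) and $\eta(i/t)=\sqrt t\,\eta(it)$. Differentiation in $t$ gives the formula for $x^{2j}e^{-\lambda x^2}$. For $F(x)=e^{-\lambda x^2}\cosh(bx)$ both sides are entire in $b$, because all Gaussians are summable on the left and integrable on the right, and we have just seen that their Taylor coefficients agree. Differentiation in $b$ gives the general case.
\end{proof}

\section{Proof of the Classification}

\subsection{Primary fields of small weight}

Recall that the central charge of a unitary positive energy representation of the Virasoro algebra is $0$, $\frac12$, or at least $\frac7{10}$, see \cite{FQS}. The first lemma is a standard consequence.

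\begin{lemma}\label{onetwo}
If $1<c<\frac65$, then $n_1=n_2=0$.
\end{lemma}
\begin{proof}
A nonzero Hermitian field of weight $1$ generates a Heisenberg algebra. Subtracting its stress-energy tensor from that of $V$ leaves a unitary Virasoro algebra of central charge $c-1\in(0,\frac12)$, which is impossible. So $V_1=0$.

The Hermitian part of $V_2$ is then a commutative real algebra under $v\cdot w=v_{(1)}w$. It has an invariant positive inner product, and its unit $\bf 1$ is half of the conformal vector. Suppose that its dimension is at least $2$. Following \cite{MN}, maximize $\langle v\cdot v,v\rangle$ on the unit sphere. A maximum point is a multiple of an idempotent $p$. At angle $\theta$ from $\bf 1$ the cubic form equals $\|{\bf 1}\|^{-1}(1+\frac32\theta^2)+O(\theta^3)$, so $p\ne{\bf 1}$. Then $2p$ and $2({\bf 1}-p)$ generate commuting unitary Virasoro algebras \cite{Miyamoto}, with positive central charges adding up to $c$. Thus $c=1$ or $c\ge\frac65$.
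\end{proof}

\begin{lemma}\label{threefour}
Suppose that $c>1$ and $n_2=0$.
\begin{itemize}
\item[(i)] If $n_3\ge1$ and $n_4=0$, then $n_6\ge1$.
\item[(ii)] If $n_4\ge1$, then $n_6\ge1$ or $n_8\ge1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $W$ be a Hermitian primary field of weight $N\in\{3,4\}$. Put
$$\G(x)=x^{2N}\langle W(\infty)W(1)W(x)W(0)\rangle,$$
normalized so that $\G(0)=1$. This is a rational function, with poles of order at most $2N$ at $1$ and $\infty$. By locality it is invariant under $x\mapsto x/(x-1)$, so it is a polynomial of degree at most $2N$ in $u=x^2/(1-x)$. Again by locality, $\G/(1+u)^{2N}$ is invariant under all six permutations of $0,1,\infty$. It is therefore a polynomial in $u/(1+u)^3$, of degree at most $2N/3$. So
\begin{equation}\label{ansatz}
\G=(1+u)^{2N}+\gamma_1\,u(1+u)^{2N-3}+\gamma_2\,u^2(1+u)^{2N-6}
\end{equation}
for some numbers $\gamma_1,\gamma_2$.

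Expand $\G=1+\sum_{j\ge1}b_{2j}G_{2j}$ in the M\"obius blocks
$$G_{2j}=x^{2j}\,{}_2F_1(2j,2j;4j;x)=u^j\,{}_2F_1(j,j;2j+\tfrac12;-\tfrac u4).$$
Modulo $u^5$ these are
\begin{gather*}
G_2=u-\tfrac1{10}u^2+\tfrac1{70}u^3-\tfrac1{420}u^4,\qquad G_4=u^2-\tfrac29u^3+\tfrac1{22}u^4,\\
G_6=u^3-\tfrac9{26}u^4,\qquad G_8=u^4 .
\end{gather*}
Eliminating $\gamma_1$ and $\gamma_2$ from (\ref{ansatz}) gives
\begin{align}
N=3:\qquad&b_6=2+\tfrac{209}{70}b_2+\tfrac29b_4,\label{rel3}\\
N=4:\qquad&b_6=\tfrac{20}9b_4-\tfrac3{14}b_2,\qquad b_8=2+\tfrac{1883}{390}b_2+\tfrac{493}{286}b_4.\label{rel4}
\end{align}

On the other hand, decompose the product $W(x)W(0)\Omega$ into Virasoro modules \cite{BPZ}. By skew-symmetry only quasi-primary vectors of even weight contribute. Thus
$$b_m=\sum_{h\le m,\ h\ {\rm even}}C_h\,\beta_{m-h}(h),$$
where $C_0=1$, and $C_h=0$ if $h\ge1$ and $n_h=0$. The coefficients are universal:
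$$\beta_j(h)=\sum_X\frac{\rho(X)^2}{\|X\|^2}.$$
Here $X$ runs over an orthogonal basis of the real quasi-primary vectors at level $j$ of $L(c,h)$. The linear functional $\rho$ equals $1$ on the lowest weight vector, and $\rho(L_{-n}v)=({\rm wt}\,v+(n-1)N)\rho(v)$ for $n\ge1$.

At the levels that we need there are at most three quasi-primary vectors, and the commutation relations give the following values. Put $Q=c(2c-1)(5c+22)(7c+68)$ and $R=1050c^2+3305c-251$. Then $\beta_0(h)=1$ and
\begin{align*}
\beta_2(0)&=\frac{2N^2}c,\qquad\beta_4(0)=\frac{2N^2(5N+1)^2}{5c(5c+22)},\\
\beta_6(0)&=\frac{N^2(14N+1)^2}{63c(70c+29)}+\frac{4N^2\big((70c+29)N^2+(42c-57)N+8c-2\big)^2}{3Q(70c+29)} .
\end{align*}
For $N=4$ we also need
\begin{align*}
\beta_2(4)&=\frac{392}{9(c+24)},\qquad\beta_4(4)=\frac{28(2209c^2+2749692c+1811378)}{1287(c+24)(c+31)(55c-6)},\\
\beta_8(0)&=\frac{95048}{2145c(105c+11)}+\frac{32(18595c+884)^2}{65c(5c+22)(105c+11)R}\\
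&\quad+\frac{32(89892c^2+200826c-4698)^2}{3Q(3c+46)(5c+3)R}.
\end{align*}

In case (i) take $N=3$. Then $C_2=C_4=0$, and (\ref{rel3}) becomes
$$C_6=\frac{4(c+2)(c+23)(5c-4)(7c+114)}{Q}.$$
This is not zero for $c>1$, so $n_6\ge1$.

In case (ii) take $N=4$ and suppose that $n_6=0$. Then $C_2=C_6=0$, and the first relation in (\ref{rel4}) gives $C_4=216(c+24)(c^2-172c+196)/Q$. The second one then gives
\begin{equation}\label{c8}
C_8=\frac{6(c-1)(c+11)(c+76)(5c+22)^2(11c+444)(14c+11)}{c(c+31)(2c-1)(3c+46)(5c+3)(7c+68)(55c-6)} .
\end{equation}
This is not zero for $c>1$, so $n_8\ge1$.
\end{proof}

\smallskip
{\it Remark.} Computations of this kind are familiar from the theory of $\mathcal W$-algebras. Up to normalization, $C_4$ is the square of the structure constant of $\mathcal W(2,4)$, and the five simple zeros of (\ref{c8}) are known exceptional central charges of that algebra, see \cite{EFH}. What matters for us is that $c=1$ is the largest zero.

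\subsection{Estimates}

From now on $1<c\le1.01$, so that $n_1=n_2=0$ and
$$a^2\le\frac1{2400},\qquad4\pi a<k:=0.257,\qquad0\le\sqrt h-P_h\le0.00021\quad(h\ge1).$$
All decimal bounds below are rounded in the safe direction. We write $\Sigma(F)$ for the left-hand side of (\ref{sum}).

On the right-hand side, the frequency $4\pi P_h$ is real for $h\ge a^2$. For $h<a^2$ it is of the form $i\kappa$ with $0<\kappa<k$. The total weight of the imaginary frequencies is
$$\ell=\nu\big([0,a^2)\big)\ge\nu(\{0\}).$$
Suppose that $V\ne L(c,0)$, and let $N\ge3$ be the least $h\ge1$ with $n_h\ge1$. We shall show that no value of $N$ is possible. By Lemma \ref{threefour}, if $N\le4$ then there are primary fields of both weights in one of the pairs
\begin{equation}\label{pairs}
(3,6),\qquad(4,6),\qquad(4,8).
\end{equation}

\begin{lemma}\label{light}
If $N\le4$, then $\ell\le0.27$. If $N$ is at least $5$, $8$, $25$ or $100$, then $\ell$ is at most $0.183$, $0.1$, $0.03$ or $0.006$, respectively.
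\end{lemma}
\begin{proof}
For $H\le N$ take $F(x)=(H-a^2-x^2)e^{-\lambda(x^2+a^2)}$. Then $F(P_h)=(H-h)e^{-\lambda h}$, so
$$\Sigma(F)\le H-(H-1)e^{-\lambda}.$$
If $N\le4$ we take $H=3$ and $\lambda=\frac13$. The fields in (\ref{pairs}) then improve this bound by $3e^{-2}$, or by the larger number $e^{-4/3}+5e^{-8/3}$. The Fourier transform is
$$\hat F(\omega)=e^{-\lambda a^2}\sqrt{\frac\pi\lambda}\;e^{-\omega^2/4\lambda}\Big(H-a^2-\frac1{2\lambda}+\frac{\omega^2}{4\lambda^2}\Big).$$
For the parameters in the table below, $\hat F>0$ on $\RR$ and $\hat F(4\pi P_1)<10^{-40}$. Hence (\ref{sum}) gives
$$\Sigma(F)\ge\ell\,\Big(\min_{0\le\kappa\le k}\hat F(i\kappa)-10^{-40}\Big).$$
As $\hat F(i\kappa)$ is a positive log-concave function of $\kappa^2$, the minimum is attained at an endpoint. We obtain:
\begin{center}
\begin{tabular}{c|ccccc}
$H$&$3$&$5$&$8$&$25$&$100$\\
$\lambda$&$1/3$&$1/4$&$1/6$&$1/10$&$1/30$\\ \hline
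upper bound for $\Sigma(F)$&$1.161$&$1.885$&$2.08$&$3.29$&$4.25$\\
lower bound for the minimum&$4.35$&$10.35$&$21.1$&$112$&$825$
\end{tabular}
\end{center}
The claim follows by division.
\end{proof}

The next lemma replaces the Cauchy--Schwarz inequality used in the Introduction. Let $g(x)=e^{-\gamma x^2}$, let $w_0,\dots,w_r$ be positive numbers and let $d>0$. Put
\begin{equation}\label{comb}
\Phi(x)=\sum_{i,j}w_iw_j\,g(x+i-j),\qquad F(x)=\Phi(x-d)+\Phi(x+d)-2\Phi(x).
\end{equation}

\begin{lemma}\label{cs}
For this test function, with $\epsilon=e^{-4\pi^2P_1^2/\gamma}$,
$$\Sigma(F)\le2\ell\,\hat\Phi(ik)\Big[\cosh(kd)-1+\epsilon\big(1-\cos(4\pi P_1d)\big)\Big].$$
\end{lemma}
\begin{proof}
We have $\hat F(\omega)=2\hat\Phi(\omega)(\cos\omega d-1)$. For real $\omega$ this is nonpositive, because $\hat\Phi(\omega)=\hat g(\omega)|\sum_jw_je^{ij\omega}|^2$. The function $\hat F(i\kappa)$ is nonnegative and increasing for $\kappa\ge0$. Finally $\hat\Phi(4\pi P_1)\le\epsilon\,\hat\Phi(0)\le\epsilon\,\hat\Phi(ik)$. Insert these three facts in (\ref{sum}).
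\end{proof}

To bound $\Sigma(F)$ from below we shall use $|g(x+ia)|=e^{\gamma a^2}g(x)$.

\begin{proposition}\label{small}
The case $N\le4$ is impossible.
\end{proposition}
\begin{proof}
In (\ref{comb}) take $\gamma=6$, $w=(1,1)$, and $d=2.5$ or $d=2.8$. Then $\hat\Phi(ik)\le2.951$ and $\epsilon\le0.0014$. For $x\ge1.73$ we have
$$g(x-d+1)\ge8g(x-1)\ge2\Phi(x),$$
so $F(P_h)\ge0$ for all $h\ge3$.

For $d=2.5$, Lemmas \ref{light} and \ref{cs} give $\Sigma(F)\le0.35$. Direct evaluation gives
$$F(ia)-F(P_1)\ge-2.24,\quad F(P_3)\ge0.70,\quad F(P_4)\ge0.66,\quad F(P_6)\ge1.97 .$$
So each of the pairs $(3,6)$ and $(4,6)$ would give $\Sigma(F)\ge0.39$.

For $d=2.8$ the two lemmas give $\Sigma(F)\le0.44$, while
$$F(ia)-F(P_1)\ge-2.04,\qquad F(P_4)\ge0.82,\qquad F(P_8)\ge1.99 .$$
So the pair $(4,8)$ would give $\Sigma(F)\ge0.77$.
\end{proof}

\begin{proposition}\label{middle}
The case $5\le N\le224$ is impossible.
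\end{proposition}
\begin{proof}
Take $\gamma=80$, $w=(2,3,2)$ and $d=P_N$. Then
$$\Phi(x)=17g(x)+12\big(g(x-1)+g(x+1)\big)+4\big(g(x-2)+g(x+2)\big),$$
and $\hat\Phi(ik)\le10.085$, $\epsilon\le0.611$. Since $d\ge2.2359$, we have $\Phi(d)\le0.047$.

If $y\le d\le x$, then $g(x-y)\le g(d-y)\,g(x-d)$. Therefore
$$F(x)\ge\big(17-2\Phi(d)\big)g(x-d)\qquad(x\ge d).$$
As $n_N\ge1$, it follows that $\sum_hn_hF(P_h)\ge16.906$. Furthermore
\begin{align*}
F(ia)&\ge-2e^{1/30}\big(\Phi(0)+\Phi(d)\big)\ge-35.25,\\
-F(P_1)&\ge23.999-\Phi(d-P_1).
\end{align*}
Altogether
\begin{equation}\label{lower}
\Sigma(F)\ge5.65-\Phi(P_N-P_1).
\end{equation}
We compare this with Lemma \ref{cs}, using $d\le\sqrt N$. The factor $1-\cos(4\pi P_1d)$ is bounded by $2$, except for $N=9$. In that case $|4\pi P_1d-12\pi|<0.01$, and the factor is less than $10^{-4}$.
\begin{center}
\begin{tabular}{c|cc|cc}
$N$&$\Phi(P_N-P_1)\le$&$\Sigma(F)\ge$&$\ell\le$&$\Sigma(F)\le$\\ \hline
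$5,6,7$&$0.14$&$5.51$&$0.183$&$5.40$\\
$9$&$4.01$&$1.64$&$0.1$&$0.64$\\
$8$ and $10,\dots,24$&$0.49$&$5.16$&$0.1$&$4.29$\\
$25,\dots,99$&$0.01$&$5.64$&$0.03$&$4.12$\\
$100,\dots,224$&$0.01$&$5.64$&$0.006$&$2.89$
\end{tabular}
\end{center}
In every row the lower bound (\ref{lower}) exceeds the upper bound.
\end{proof}

Because of the factor $\cosh(kd)$, a fixed bound on $\ell$ cannot deal with all large $N$. For these we choose a test function to which the imaginary frequencies contribute with the favourable sign.

\begin{proposition}\label{large}
The case $N\ge225$ is impossible.
\end{proposition}
\begin{proof}
Let $g(x)=e^{-x^2/32}$ and $d=P_N-6.5\ge8.49$. Put
\begin{gather*}
\Psi(x)=(x-4.2)\,g(x),\qquad\Theta(x)=\Big(6.2-\frac{x^2}{16}\Big)g(x),\\
E(x)=\Psi(x-d)+\Psi(-x-d),\qquad F=E-2\Theta .
\end{gather*}
Then $\hat\Psi(\omega)=(16i\omega-4.2)\,\hat g(\omega)$ and $\hat\Theta(\omega)=(5.2+16\omega^2)\,\hat g(\omega)$.

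For real $\omega$ we have $|\hat\Psi|\le\hat\Theta$, since $256\omega^4-89.6\,\omega^2+9.4>0$. Hence $\hat F\le0$ on $\RR$. For $|\kappa|\le k$ we have $\hat\Psi(i\kappa)<0$, since $16k<4.2$. Hence $\hat F(i\kappa)\le-2\hat\Theta(i\kappa)<-80$. Finally $|\hat F(4\pi P_1)|<1$, so the last term of (\ref{sum}) is outweighed by the contribution of $h=0$ to the integral. Thus $\Sigma(F)\le0$.

On the other hand, let $x\ge P_N$. Then $\Theta(x)\le0$ and $g(x+d)\le e^{-x}g(x-d)$, so
$$F(x)\ge(2.3-2xe^{-x})\,g(x-d)>0 .$$
In particular $\sum_hn_hF(P_h)\ge F(P_N)\ge0.61$. Next,
$$\Psi''(x)=\Big[\frac{(x-4.2)(x^2-16)}{256}-\frac x8\Big]g(x).$$
This is negative for $x\le-7$, so $E(0)\ge E(P_1)$. It has modulus at most $1$ on the segment from $-d-ia$ to $-d+ia$, so $|E(ia)-E(0)|\le a^2<0.001$. Lastly $2\big(\Theta(ia)-\Theta(P_1)\big)\le0.51$. Therefore $\Sigma(F)\ge0.61-0.001-0.51>0$, a contradiction.
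\end{proof}

Propositions \ref{small}, \ref{middle} and \ref{large} show that $n_h=0$ for all $h\ge1$. So the vacuum is cyclic for the Virasoro subnet, and we have proved the following.

\begin{theorem}\label{main}
Let $\A$ be a conformal net on $S^1$ with central charge $1<c\le1.01$. Then $\A$ coincides with its Virasoro subnet. Thus for each such $c$ there is exactly one conformal net up to isomorphism, namely $\vir$.
\end{theorem}

By \cite{Carpi,Weiner06,Weiner17}, the charged sectors of every net in this range are therefore known as well: they are the modules $L(c,h)$ with $h>0$. The consequence for rational theories is that there are none.

\begin{corollary}
Let $1<c\le1.01$. There is no strongly additive conformal net of central charge $c$, and in particular no completely rational one. There is no simple unitary strongly rational vertex operator algebra of central charge $c$.
\end{corollary}
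\begin{proof}
For $c>1$ the net $\vir$ is not strongly additive \cite{BSM}. By \cite{OpenAI}, every simple unitary strongly rational vertex operator algebra generates a completely rational conformal net, which has the same central charge.
\end{proof}

\smallskip
{\it Remark.} The theorem shows that the chiral nets of a two-dimensional theory with central charge in this range are Virasoro nets. It does not decide whether such a two-dimensional theory, necessarily irrational, can be modular invariant. We expect that $1.01$ can be replaced by any number less than $8/7$, but the estimates given here do not reach that far.

\end{document}
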